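\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand \R {\mathbb{R}}
\newcommand \E {\mathbb{E}}
\def\P{\mathbb{P}}
\newcommand \ind {\mathbf{1}}
\newcommand \e {\varepsilon}
\newcommand \la {\langle}
\newcommand \ra {\rangle}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cS{\mathcal S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\title{Natural selection in the heavy-tailed spatial $\Lambda$-Fleming-Viot process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an allele with selective advantage $s$ in a population that lives in $\R^d$ and evolves according to the spatial $\Lambda$-Fleming-Viot process. Each extinction-recolonisation event replaces a fixed fraction $u<1$ of the local population, and the radii of events are heavy-tailed, so that an ancestral lineage is asymptotically stable of index $\alpha\in(1,2)$. We show that the effect of selection is governed by an exponent $\theta\in(0,1)$, the root of an explicit equation involving $d$, $\alpha$ and $u$. First, over times of order $n$ the critical strength of selection is $n^{-(1-\theta/\alpha)}$. At this strength the allele frequencies converge to the indicator function of an evolving random set. Its dual is a system of dependent stable processes that coalesce and branch at infinite rate, a counterpart in every dimension of the point set of the Brownian net. Second, a new mutant fixes with probability asymptotic to a constant times $s^{d/(\alpha-\theta)}$, in place of Haldane's linear law. Third, the favoured allele advances at a finite speed, of order $s^{(\alpha-1)/(\alpha-\theta)}$, although the corresponding fractional Fisher-KPP equation spreads exponentially fast.
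\end{abstract}

\section{Introduction}

This article concerns the fate of a favoured allele in a population that is spread over $\R^d$ and suffers extinction and recolonisation on all spatial scales. There are three basic questions about such an allele. How strong must selection be to leave a trace over large distances and times? How likely is a new mutant to take over? How fast does it spread? Classically, a mutant with small advantage $s$ fixes with probability proportional to $s$ (Haldane \cite{Hal}), and advances as a wave of constant speed (Fisher \cite{Fis}). Maruyama \cite{Mar} showed that conservative migration does not alter the fixation probability, while Barton \cite{Bar} found that local extinctions can change it substantially.

The \emph{spatial $\Lambda$-Fleming-Viot process} (SLFV) of \cite{BEV10} is a natural setting for these questions, since it allows for both genetic drift and large demographic events in a continuum of any dimension. Mathematically, selection adds branching to the system of coalescing ancestral lineages. The known scaling limits of this system either have finite branching rate, or belong to the one-dimensional world of the Brownian net of Sun \& Swart \cite{SS}, where the ordering of paths is the main tool. With heavy-tailed events we shall find infinite branching rate in every dimension, and no ordering is available.

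\subsection{The spatial $\Lambda$-Fleming-Viot process with selection}

Fix $d\geq1$, $\alpha\in(1,2)$ and an \emph{impact} $u\in(0,1)$, and let $s\in[0,1]$. There are two types, $0$ and $1$, and $w(t,x)$ is the frequency of the favoured type $1$ at site $x$ and time $t$. The state space $\Xi$ consists of the measurable functions $\R^d\to[0,1]$, identified when equal almost everywhere. It is compact and metrisable for vague convergence of the measures $w(x)dx$. We write $V_r$ for the volume of a ball of radius $r$.

Let $\Pi$ be a Poisson point process on $\R\times\R^d\times(0,\infty)$ with intensity $dt\otimes dx\otimes\mu(dr)$, where
$$
\mu(dr)=r^{-\alpha-d-1}\ind_{\{r\geq1\}}\,dr .
$$
At an event $(t,x,r)\in\Pi$:
\begin{enumerate}
\item Two potential parents are sampled at independent uniform locations $z,z'\in B(x,r)$. Their types $k,k'$ are independent Bernoulli variables with parameters $w(t-,z)$ and $w(t-,z')$.
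\item With probability $1-s$ the event is \emph{neutral} and the offspring have type $k$. Otherwise it is \emph{selective} and they have type $\max(k,k')$.
\item Throughout $B(x,r)$, a fraction $u$ of the population is replaced by offspring.
\end{enumerate}
This defines a Feller process with c\`adl\`ag paths in $\Xi$ (Etheridge, V\'eber \& Yu \cite[Theorem~1.2]{EVY}).

\subsection{Main results}

In the neutral case $s=0$, Berestycki, Etheridge \& V\'eber \cite{BEV13} started this model from a half-space of $1$'s and proved that $w(nt,n^{1/\alpha}x)$ converges to the indicator function of a random set. The limit is dual to a system of coalescing, dependent $\alpha$-stable processes.

Selection has been understood in two other regimes. For \emph{bounded} radii and fixed impact, the critical strength of selection over times of order $n$ is $n^{-1/2}$ in $d=1$, $(\log n)/n$ in $d=2$ and $1/n$ in $d\geq3$. The genealogy converges to the Brownian net when $d=1$ and $u=1$ (Etheridge, Freeman \& Straulino \cite{EFS}; see \cite{SSY} for lattice walks that may cross), and to branching Brownian motion when $d\geq2$ (Etheridge, Freeman, Penington \& Straulino \cite{EFPS}). For heavy-tailed radii and an impact that \emph{tends to zero}, the limit is a fractional Fisher-KPP equation, with noise only in $d=1$ \cite{EVY}. Here we keep both the heavy tails and the fixed impact, as in \cite{BEV13}.

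Our answers involve a single exponent. Let $e$ be a unit vector and, for $0\leq p<\alpha$, set
\begin{align*}
\gamma_p(r)&:=2u\int_{B(e,r)}dy\,\big(1-u\ind_{\{|y|\leq r\}}\big)\int_{B(y,r)}\frac{dz}{V_r}\,\big(|z|^p-1\big)-u^2\,\mathrm{Vol}\big(B(0,r)\cap B(e,r)\big),\\
\Psi(p)&:=\int_0^\infty\frac{dr}{r^{\alpha+d+1}}\,\gamma_p(r).
\end{align*}
Thus $\Psi(p)$ is the drift of the $p$-th power of the distance between two limiting neutral lineages, when that distance is $1$. We check in Lemma~\ref{lem:pair} that there is a unique $\theta=\theta(d,\alpha,u)\in(0,1)$ such that
$$
\Psi(\theta)=0 .
$$

\begin{theorem}\label{th:limit}{\bf (Scaling limit)}
Let $w^n(t,x):=w(nt,n^{1/\alpha}x)$, where $w$ has selection coefficient $s_n$. Suppose that the deterministic initial conditions $w^n(0,\cdot)$ converge in $\Xi$ to $w_0$, and that
$$
n^{1-\theta/\alpha}s_n\longrightarrow\sigma\in[0,\infty].
$$
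\begin{enumerate}
\item If $\sigma<\infty$, then $w^n$ converges in distribution in $D_\Xi[0,\infty)$ to a Feller process $w^{(\sigma)}$. For each $t>0$, $w^{(\sigma)}(t,\cdot)$ is almost surely the indicator function of a set. The process $w^{(0)}$ is the neutral limit. If $\sigma>0$ and $w_0\equiv p\in(0,1)$, then $\E[w^{(\sigma)}(t,x)]-p$ lies between two positive multiples of $t^{1-\theta/\alpha}$ for small $t$.
\item If $\sigma=\infty$ and $w_0\neq0$, then $w^n(t,\cdot)\to1$ in probability for every $t>0$.
\end{enumerate}
\end{theorem}

The dual of $w^{(\sigma)}$ is identified in Proposition~\ref{prop:dual}. The next two theorems concern the original, unscaled process.

\begin{theorem}\label{th:fix}{\bf (Probability of fixation)}
There exist $s_0>0$ and $\kappa\in(0,\infty)$, depending only on $d,\alpha,u$, with the following properties.
\begin{enumerate}
\item If $0<s\leq s_0$ and $w(0,\cdot)$ is integrable, there is an event $F$ such that $w(t,\cdot)$ converges in probability to the constant function $\ind_F$ as $t\to\infty$. Outside $F$, $\int w(t,x)dx\to0$ almost surely.
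\item If $w(0,\cdot)=w_0$ is a fixed nonzero function with bounded support, then
$$
\P[F]\sim\kappa\,s^{d/(\alpha-\theta)}\int_{\R^d}w_0(x)\,dx\qquad\text{as }s\to0 .
$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:speed}{\bf (Speed of advance)}
Let $0<s\leq s_0$ and $w(0,x)=\ind_{\{x_{(1)}\leq0\}}$, where $x_{(1)}$ is the first coordinate of $x$. There is a $v(s)\in(0,\infty)$ such that, for every $\delta>0$, as $t\to\infty$,
$$
\inf_{x_{(1)}\leq(v(s)-\delta)t}\E[w(t,x)]\to1,\qquad\sup_{x_{(1)}\geq(v(s)+\delta)t}\E[w(t,x)]\to0 .
$$
Moreover, with constants $c,C\in(0,\infty)$ depending only on $d,\alpha,u$,
$$
c\,s^{(\alpha-1)/(\alpha-\theta)}\leq v(s)\leq C\,s^{(\alpha-1)/(\alpha-\theta)} .
$$
\end{theorem}

\begin{rmk}
In the biologically important case $d=2$, the exponent $2/(\alpha-\theta)$ is greater than one, so a weakly favoured mutant is far less likely to fix than Haldane's formula predicts. Nonlinear fixation probabilities are known for non-spatial populations with skewed offspring distributions \cite{BBDP}, where the exponent is read off from the tail of that distribution. Here the impact $u$ enters the exponent, through $\theta$.
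\end{rmk}

\begin{rmk}
Solutions of the fractional Fisher-KPP equation spread exponentially fast \cite{CR}. Theorem~\ref{th:speed} shows that this acceleration is lost for every fixed impact. That the speed is finite for a given $s$ is close in spirit to the linear growth theorem of Gou\'er\'e \& Marchand \cite{GM}; the main point is its dependence on $s$.
\end{rmk}

\begin{rmk}
We do not treat $u=1$, and we determine $v(s)$ only up to constants. Our dual is a Markov process of finite sets; we do not construct a net as a set of paths.
\end{rmk}

Several ideas in the proofs come from elsewhere. The equation for $\theta$ is Cram\'er's condition for a self-similar Markov process (see \cite{Riv}). The argument for Lemma~\ref{lem:pair}$(ii)$ and $(iv)$ follows the boundary Harnack principle for stable processes \cite{BKK}. Steering a lineage through a branching dual goes back to Bramson \& Griffeath \cite{BG}, and the last step of \S\ref{s:speed} is a greedy path estimate of the kind used in \cite{GM}. The main new ingredient is Lemma~\ref{lem:deriv}. It shows that the neutral genealogy has a `derivative of order $\theta$' with respect to the insertion of a lineage, and this replaces the ordering of paths.

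In \S\ref{s:heur} we explain the exponents informally. In \S\ref{s:dual} we introduce the dual process and establish estimates for one and two lineages. Theorems~\ref{th:limit}, \ref{th:fix} and \ref{th:speed} are proved in \S\ref{s:limit}, \S\ref{s:fix} and \S\ref{s:speed} respectively.

\section{Heuristics}\label{s:heur}

Nothing in this section is used in the proofs. Backwards in time, a lineage splits at a rate of order $s$ into two potential ancestors, at a distance of order one from each other. The $\theta$-th power of their distance is nearly a martingale, so they reach distance $L$ before coalescing with probability of order $L^{-\theta}$. In the time $L^\alpha$ that a lineage needs to travel a distance $L$, we therefore see about $sL^{\alpha-\theta}$ branches that are visible on that scale. Selection and drift balance when
$$
L=s^{-1/(\alpha-\theta)} .
$$
Setting $L=n^{1/\alpha}$ gives the scaling in Theorem~\ref{th:limit}.

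Below this scale the mass of a mutant is nearly a martingale, so it reaches $L^d$ with probability of order $L^{-d}$. From then on selection carries it, and the front moves a distance $L$ in each period of length $L^\alpha$. This gives the exponents in Theorems~\ref{th:fix} and \ref{th:speed}. There is no acceleration because a large event has at most two potential parents, however many lineages it covers. A large cloud of potential ancestors is therefore no better at making very long jumps than a single lineage.

\section{Duality and ancestral lineages}\label{s:dual}

\subsection{Rescaling and duality}

For $\e\in(0,1]$, the process $w(\e^{-\alpha}t,\e^{-1}x)$ is the same model with $\mu$ replaced by
$$
\mu_\e(dr)=r^{-\alpha-d-1}\ind_{\{r\geq\e\}}\,dr .
$$
From now on $w$ denotes this rescaled process, and we put
$$
\beta:=\theta/\alpha\in(0,1),\qquad\sigma_\e:=\e^{\theta-\alpha}s .
$$
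Theorem~\ref{th:limit} corresponds to $\e=n^{-1/\alpha}$ and $\sigma_\e\to\sigma$. Constants $c,C$ may change from line to line and never depend on $\e$. We write $f\asymp g$ if $cg\leq f\leq Cg$.

Attach to each event its parental locations, and uniform variables with which to sample the parental types and to decide whether it is selective. The events covering $x$ before time $t$, those covering their parents, and so on, are dominated by a branching process of finite rate. Hence $w(t,x)$ is almost surely determined by finitely many events. This constructs the process for all $s$ on one probability space, and $w(t,x)$ is nondecreasing in $s$.

The dual process $(\cA_t)_{t\geq0}$ takes values in the space $\cS$ of nonempty finite subsets of $\R^d$, topologised as a disjoint union over cardinalities. At an event, each point of $\cA_{t-}$ in the ball is \emph{marked} independently with probability $u$. If some point is marked, the marked points are replaced by $\{z\}$ for a neutral event and by $\{z,z'\}$ for a selective one. Write $\cA_t(A)$ for the process started from $A$, and $Q^\e_t(A)$ for its law. By \cite[\S1.2]{EVY}, if $w(0,\cdot)=w_0$ then for almost every $A$
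\begin{equation}\label{duality}
\E\Big[\prod_{a\in A}(1-w(t,a))\Big]=Q^\e_tf_{w_0}(A),\qquad\text{where }f_{w_0}(A):=\prod_{a\in A}(1-w_0(a)).
\end{equation}
We always take the version of $\E[w(t,x)]$ given by (\ref{duality}).

We attach the marking variables to pairs (event, site). Then all the duals are defined together, and they are \emph{additive}: $\cA_t(A)=\bigcup_{a\in A}\cA_t(a)$. The path that starts from a point and follows the first parent $z$ whenever it is marked will be called a \emph{lineage}. The lineages started from $A$ form the neutral dual $\cA^0_t(A)\subset\cA_t(A)$, whose law we denote by $P^\e_t(A)$. We need the following result about it.

\begin{prop}[{\cite[Proposition 5.1 and Lemma 5.2]{BEV13}}]\label{prop:BEV}
For $A\in\cS$, the finite-dimensional distributions of $\cA^0(A)$ converge weakly, as $\e\to0$, to those of a Markov system of coalescing $\alpha$-stable processes. In the limit, the infimum over all times of the distances between distinct lineages is almost surely positive.
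\end{prop}

In \cite{BEV13} $\e^{-\alpha}$ is an integer, but the proof makes no use of this. We write $P_t(A)$ for the limit of $P^\e_t(A)$, and $\|\cdot\|$ for the total variation norm of a signed measure.

\subsection{One lineage}

A lineage is a compound Poisson process whose law is invariant under rotations and reflections. Its L\'evy measure has density
$$
\iota(z)=u\int\mu_\e(dr)\,\frac{\mathrm{Vol}(B(0,r)\cap B(z,r))}{V_r}\asymp(|z|\vee\e)^{-\alpha-d}.
$$

\begin{lemma}\label{lem:one}
Let $\delta>0$ and let $S$ be a stopping time.
\begin{enumerate}
\item[(i)] The probability that, by time $S$, a lineage $\xi$ has left $B(\xi_0,\delta)$ or has been covered by an event of radius at least $\delta$ is at most $C\delta^{-\alpha}\E[S]$. In particular, $\E|\xi_t-\xi_0|^p\leq C_pt^{p/\alpha}$ for $0<p<\alpha$.
\item[(ii)] If $A_1,A_2\in\cS$ are at distance at least $\delta$, there is a copy of $\cA^0(A_2)$ that is independent of the lineages started from $A_1$, and differs from $\cA^0(A_2)$ by time $S$ with probability at most $C|A_1\cup A_2|\delta^{-\alpha}\E[S]$. The copy does not depend on $S$.
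\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Events of radius at least $\delta$ cover $\xi$ at rate at most $C\delta^{-\alpha}$. The jumps due to smaller events form a martingale whose variance grows at rate at most $C\delta^{2-\alpha}$. Doob's inequality gives $(i)$.

For $(ii)$, let $\Pi'$ be an independent copy of $\Pi$. Drive the copy by the events of $\Pi$ that cover no lineage from $A_1$, together with the events of $\Pi'$ that do cover one. Exchanging $\Pi$ and $\Pi'$ on a predictable region yields two independent Poisson processes, which proves independence. The copy agrees with $\cA^0(A_2)$ until an event of $\Pi\cup\Pi'$ covers lineages from both groups. For this, either some lineage must move by more than $\delta/4$ or the radius must be at least $\delta/4$, and we apply $(i)$. \hfill$\Box$

\subsection{Two lineages}

Let $X,Y$ be two lineages, $\tau$ their coalescence time and $D=X-Y$. Then $D$ is a Markov jump process absorbed at $0$, whose law from $D_0=x$ we denote by $\P_x$. From $x\neq0$ it jumps to $0$ at rate $q(x)$, and to $dz$ at rate $j(x,z)dz$, where
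\begin{equation}\label{rates}
q(x)\asymp(|x|\vee\e)^{-\alpha},\qquad2(1-u)\,\iota(z-x)\leq j(x,z)\leq2\,\iota(z-x).
\end{equation}
Indeed, when one lineage is marked, the other is unmarked with probability at least $1-u$. Let
$$
T_R:=\inf\{t\geq0:\ D_t=0\text{ or }|D_t|>R\}.
$$

\begin{lemma}\label{lem:pair}
The function $\Psi$ has a unique zero $\theta$ in $(0,1)$. There is a function $h$ on $\R^d$ with $h(0)=0$, $h(x)\asymp(1+|x|)^\theta$ for $x\neq0$, and $h(x)\sim|x|^\theta$ at infinity, such that $h_\e(x):=\e^\theta h(x/\e)$ has the following properties.
\begin{enumerate}
\item[(i)] $\E_x[h_\e(D_{T_R})]=h_\e(x)$ for all $R>0$.
\item[(ii)] For $R\geq\e$, $\E_x[T_R]\leq Ch_\e(x)R^{\alpha-\theta}$. The reverse inequality holds, with another constant, if $|x|\leq R/2$.
\item[(iii)] $\P_x[\tau>t]\leq Ch_\e(x)t^{-\beta}$. The reverse inequality holds, with another constant, if $|x|\vee\e\leq t^{1/\alpha}$.
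\item[(iv)] If $\e\leq\rho\leq R$ and $|U|\leq h_\e$, the oscillation of $\E_x[U(D_{T_R})]/h_\e(x)$ over $0<|x|\leq\rho$ tends to $0$ as $\rho/R\to0$, uniformly in $\e$ and $U$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} We have $\gamma_p(r)=O(r^{d+p})$ at infinity and, by symmetry and Taylor's formula, $\gamma_p(r)=O(r^{d+2})$ at $0$. Hence $\Psi$ is finite, continuous and convex on $[0,\alpha)$, and clearly $\Psi(0)<0$. Now $\gamma_1(r)$ is the drift of $|D|$ at $D=e$ due to events of radius $r$. The corresponding drift of $D$ is zero, so $\gamma_1(r)$ is also the drift of $|D|-\la D,e\ra$. This is nonnegative, and it is positive for large $r$ because $u<1$. Thus $\Psi(1)>0$. It follows that $\theta$ exists, is unique, and that $\Psi<0$ on $[0,\theta)$.

By scaling we may take $\e=1$ in the rest of the proof. Let $\cL$ be the generator of $D$ and $\phi_p(x)=|x|^p\ind_{\{x\neq0\}}$. The function $\cL\phi_p$ is bounded on the unit ball, and for $|x|\geq1$
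$$
\cL\phi_p(x)=|x|^{p-\alpha}\int_{1/|x|}^\infty\frac{dr}{r^{\alpha+d+1}}\,\gamma_p(r)=\Psi(p)|x|^{p-\alpha}+O(|x|^{p-2}).
$$
Choose $p\in(0,\theta)$ with $p-\alpha>\theta-2$. Since $\Psi(p)<0$ and $\cL\phi_0=-q$, for $K$ large the function $\phi=\phi_p+K\phi_0$ satisfies
$$
-\cL\phi(x)\geq c(1+|x|)^{p-\alpha}\geq c\,|\cL\phi_\theta(x)|,\qquad x\neq0 .
$$
Dynkin's formula, which applies because lineages have moments of all orders below $\alpha$, gives $\E_x\int_0^\infty|\cL\phi_\theta(D_t)|dt\leq C\phi(x)$. Therefore
$$
h(x):=\lim_{t\to\infty}\E_x[\phi_\theta(D_t)]=\phi_\theta(x)+\E_x\int_0^\infty\cL\phi_\theta(D_t)\,dt
$$
exists, is nonnegative, and satisfies $|h-\phi_\theta|\leq C\phi$. By the Markov property and dominated convergence, $h(D_t)$ is a martingale. By (\ref{rates}), from any nonzero point of a bounded set, the first jump of $D$ lands in the region where $h\geq1$ with probability bounded below. So $h$ is bounded below away from $x=0$, and it has all the stated size properties.

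$(i)$ Since $q$ is bounded below on $B(0,R)\setminus\{0\}$, $T_R$ is finite. By Fatou's lemma $h(D_{T_R})$ is integrable. Together with a constant it dominates the stopped martingale, so optional stopping applies.

$(ii)$ We may assume $0<|x|\leq R$. By the compensation formula and (\ref{rates}),
\begin{equation}\label{exit}
\P_x[D_{T_R}\in dz]\asymp\E_x[T_R]\,|z|^{-\alpha-d}\,dz\qquad\text{on }\{|z|\geq2R\}.
\end{equation}
Integrating against $h$ and using $(i)$ gives the upper bound. If $|x|\leq R/2$, apply $(i)$ at time $T_{R/2}$. Jumps to $\{|z|>3R/4\}$ contribute at most $CR^{\theta-\alpha}\E_x[T_{R/2}]$, so
$$
h(x)\leq CR^{\theta-\alpha}\,\E_x[T_{R/2}]+CR^\theta\,\P_x\big[R/2<|D_{T_{R/2}}|\leq3R/4\big].
$$
From a point of this annulus, $T_R$ has mean at least $cR^\alpha$, by Lemma~\ref{lem:one}$(i)$ with $\delta=R/10$. Both terms are therefore at most $CR^{\theta-\alpha}\E_x[T_R]$.

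$(iii)$ The upper bound is trivial if $t<1$. Otherwise take $R=t^{1/\alpha}$, and apply $(i)$ and $(ii)$ to
$$
\P_x[\tau>t]\leq\P_x[D_{T_R}\neq0]+t^{-1}\E_x[T_R].
$$
For the lower bound take $R=Kt^{1/\alpha}$ with $K$ large. By $(ii)$ and (\ref{exit}), $|D_{T_R}|\geq2R$ with probability at least $ch(x)R^{-\theta}$. By Lemma~\ref{lem:one}$(i)$, the lineages then remain distinct for a further time $t$ with probability at least $1/2$.

$(iv)$ Let $g(x)=\E_x[U(D_{T_R})]/h(x)$, so that $|g|\leq1$, and let $\omega(\rho)$ be its oscillation over $0<|x|\leq\rho$. If $1\leq\rho\leq R/2$ and $0<|x|\leq\rho$, then $g(x)$ is the integral of $g$ against the probability measure
$$
h(x)^{-1}h(z)\,\P_x[D_{T_{2\rho}}\in dz].
$$
By $(ii)$ and (\ref{exit}), on $\{|z|\geq4\rho\}$ this measure has a density comparable to $\rho^{\alpha-\theta}|z|^{\theta-\alpha-d}$, whatever $x$ may be. These measures thus share a common part of mass $c$ in $B(0,5\rho)$, and give mass at most $CN^{\theta-\alpha}$ to $\{|z|>N\rho\}$ for $N\geq5$. Hence
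$$
\omega(\rho)\leq(1-c)\,\omega(N\rho)+CN^{\theta-\alpha}.
$$
Iterating, $\omega(\rho)\leq2(1-c)^k+CN^{\theta-\alpha}$ whenever $N^k\rho\leq R$. It remains to choose $N$ and $k$ large. \hfill$\Box$

\medskip
By running the lineages from two lists of points together, we deduce from $(iii)$ that
\begin{equation}\label{coupling}
\big\|P^\e_t(\{a_1,\ldots,a_k\})-P^\e_t(\{b_1,\ldots,b_k\})\big\|\leq Ct^{-\beta}\sum_{i=1}^kh_\e(a_i-b_i).
\end{equation}
Repetitions are allowed in both lists.

\section{Proof of Theorem \ref{th:limit}}\label{s:limit}

Part 2 of the theorem is proved in \S\ref{s:fix}, just after the statement of Lemma~\ref{lem:large}. Part 1 rests on the next two results.

\begin{prop}\label{prop:dual}
Suppose that $\sigma_\e\to\sigma<\infty$ as $\e\to0$. For $t>0$ and $A\in\cS$, $Q^\e_t(A)$ converges in total variation to an absolutely continuous probability measure $Q_t(A)$, which depends on the sequence $(\sigma_\e)$ only through $\sigma$. The kernels $Q_t$ form a semigroup and satisfy
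\begin{equation}\label{limiteq}
Q_t=P_t+\sigma\int_0^tQ_{t'}\,\cK_{t-t'}\,dt',\qquad\cK_t(A):=c_*\sum_{a\in A}\ \lim_{y\to a}\frac{P_t(A\cup\{y\})-P_t(A)}{|y-a|^\theta}.
\end{equation}
The last limit exists in total variation, and $c_*\in(0,\infty)$ is given by (\ref{cstar}).
\end{prop}

\begin{lemma}\label{lem:apriori}
Let $\chi(t):=\E|\cA_t(0)|$. Uniformly for bounded $t$ and $\sigma_\e$,
\begin{enumerate}
\item[(i)] $\E\big[|\cA_t(A)|^2\big]\leq C|A|^2$ and $\|Q^\e_t(A)-P^\e_t(A)\|\leq C|A|\sigma_\e t^{1-\beta}$;
\item[(ii)] $\E|\cA_t(y)\setminus\cA_t(x)|\leq Ch_\e(x-y)t^{-\beta}$.
\end{enumerate}
Moreover, if $\sigma_\e t^{1-\beta}$ is small enough and $t\geq(8\e)^\alpha$, then
\begin{enumerate}
\item[(iii)] $c\,\sigma_\e t^{1-\beta}\leq\P[|\cA_t(0)|\geq2]\leq\chi(t)-1\leq C\sigma_\e t^{1-\beta}$.
\end{enumerate}
\end{lemma}

Let us first deduce part 1 of Theorem~\ref{th:limit}. Together with the constants, the functions
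$$
I(w)=\int_{(\R^d)^k}dx_1\ldots dx_k\ \psi(x_1,\ldots,x_k)\prod_{i=1}^k(1-w(x_i)),\qquad k\geq1,\ \psi\in L^1,
$$
span a dense subalgebra of $C(\Xi)$. By (\ref{duality}), the semigroup of the rescaled SLFV maps $I$ to the function $w\mapsto\int\psi\,Q^\e_tf_w$. Since $|f_w|\leq1$, Proposition~\ref{prop:dual} shows that this converges to $\int\psi\,Q_tf_w$, \emph{uniformly in $w$}. The Feller semigroups therefore converge strongly to a conservative, positive contraction semigroup on $C(\Xi)$.

Let $p_t$ be the transition density of a limiting lineage. Lemma~\ref{lem:apriori}$(i)$ and Lemma~\ref{lem:one}$(ii)$ give
$$
Q_tf_w(A)=\prod_{a\in A}\big(1-p_t*w(a)\big)+o(1)\qquad\text{as }t\to0 .
$$
As $p_t*w\to w$ locally in $L^1$, the limiting semigroup is pointwise continuous at $t=0$, and so it is Feller. Strong convergence of Feller semigroups, together with convergence of the initial laws, implies convergence in $D_\Xi[0,\infty)$ \cite[Theorem~4.2.5]{EK}.

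By Lemma~\ref{lem:apriori}$(ii)$, for almost every $(x,y)$,
$$
\E\big[w^{(\sigma)}(t,y)\big(1-w^{(\sigma)}(t,x)\big)\big]=Q_tf_{w_0}(\{x\})-Q_tf_{w_0}(\{x,y\})\leq C|x-y|^\theta t^{-\beta}.
$$
Averaging over $y$ in a shrinking ball around $x$, we find that $w^{(\sigma)}(1-w^{(\sigma)})$ vanishes almost everywhere at time $t$. If $\sigma=0$, then $Q_t=P_t$. Finally, if $w_0\equiv p$, then
$$
\E[w(t,x)]-p=\E\big[1-p-(1-p)^{|\cA_t(0)|}\big]
$$
lies between $p(1-p)\,\P[|\cA_t(0)|\geq2]$ and $\P[|\cA_t(0)|\geq2]$. We apply Lemma~\ref{lem:apriori}$(iii)$ and let $\e\to0$. This proves part 1. \hfill$\Box$

\medskip
It remains to prove Lemma~\ref{lem:apriori} and Proposition~\ref{prop:dual}. The generator of $\cA$ is that of $\cA^0$ plus $\sigma_\e\cB$, where
$$
\cB f(A):=\e^{\alpha-\theta}\int\mu_\e(dr)\int_{\R^d}dy\ \E\Big[\big(f(A^*\cup\{z,z'\})-f(A^*\cup\{z\})\big)\ind_{\{A^*\neq A\}}\Big].
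$$
Here $z,z'$ are the parents of an event in $B(y,r)$, and $A^*$ is the set of points of $A$ that it leaves unmarked. For fixed $\e$ the jump rate is at most linear in $|A|$, and $|\cA_t|$ is dominated by a Yule process. So, on functions of polynomial growth in $|A|$, we have Duhamel's formulae
\begin{equation}\label{duhamel}
Q^\e_t=P^\e_t+\sigma_\e\int_0^tQ^\e_{t'}\,\cB P^\e_{t-t'}\,dt'=P^\e_t+\sigma_\e\int_0^tP^\e_{t'}\,\cB Q^\e_{t-t'}\,dt' .
\end{equation}

Let $\nu_\e(dz,dz')$ be $\e^{\alpha-\theta}$ times the rate at which a point at the origin is marked by an event with parents $z,z'$. A change of variables shows that
\begin{equation}\label{cstar}
\int h_\e(z-z')\,d\nu_\e=u\int_1^\infty\mu(dr)\,V_r\int_{B(0,r)^2}\frac{dz\,dz'}{V_r^2}\,h(z-z')=:c_* .
\end{equation}
This does not depend on $\e$, and it is finite because $\theta<\alpha$. Thus Lemma~\ref{lem:pair}$(iii)$ gives
\begin{equation}\label{kbound}
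k(t):=\int\P_{z-z'}[\tau>t]\,d\nu_\e\leq Ct^{-\beta},\qquad\|\cB P^\e_t(A)\|\leq2|A|\,k(t).
\end{equation}
Keeping only the radii in $[\e,2\e]$, we also get $k(t)\geq ct^{-\beta}$ for $t\geq(4\e)^\alpha$.

The $j$-fold convolution power of $t^{-\beta}$ is
\begin{equation}\label{conv}
\frac{\Gamma(1-\beta)^j}{\Gamma(j(1-\beta))}\,t^{j(1-\beta)-1}.
\end{equation}
Consequently, Gronwall's lemma holds for the kernel $t^{-\beta}$ on bounded intervals.

\medskip
\noindent{\bf Proof of Lemma \ref{lem:apriori}.}
$(i)$ Adding a point to the initial state of $\cA^0$ adds at most one point at time $t$, and adds none once the new lineage has coalesced. So $f(A)=|A|^2$ satisfies $P^\e_tf\leq f$ and $0\leq\cB P^\e_tf\leq3k(t)f$. The first formula in (\ref{duhamel}) and Gronwall's lemma give the moment bound. The second assertion then follows from (\ref{duhamel}) and (\ref{kbound}).

$(ii)$ Now let $f(A)=|A|$, and put
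$$
m_t(x-y):=\E|\cA_t(y)\setminus\cA_t(x)|=Q^\e_tf(\{x,y\})-Q^\e_tf(\{x\}),\qquad g(t):=\int m_t(z-z')\,d\nu_\e .
$$
By additivity, $0\leq Q^\e_tf(A^*\cup\{z,z'\})-Q^\e_tf(A^*\cup\{z\})\leq m_t(z-z')$. Hence $0\leq\cB Q^\e_tf(A)\leq|A|g(t)$. Apply the second formula in (\ref{duhamel}) to $\{x,y\}$ and to $\{x\}$, and subtract. The two neutral systems agree after time $\tau$, so
\begin{equation}\label{renewal}
m_t(x-y)\leq\P_{x-y}[\tau>t]+2\sigma_\e\int_0^t\P_{x-y}[\tau>t']\,g(t-t')\,dt' .
\end{equation}
Integrating against $\nu_\e$ gives $g\leq k+2\sigma_\e\,k*g$. For fixed $\e$ the function $g$ is locally bounded, so we may iterate and obtain $g(t)\leq Ct^{-\beta}$. Substituting this into (\ref{renewal}) proves $(ii)$.

$(iii)$ The first formula in (\ref{duhamel}) gives $\chi\leq1+\sigma_\e\,k*\chi$. When $\sigma_\e t^{1-\beta}$ is small, this yields the upper bound and shows that $\chi\leq3/2$ on $[0,t]$. Next take $f(A)=\ind_{\{|A|\geq2\}}$. Then $\cB P^\e_tf$ is nonnegative, and equals $k(t)$ on singletons. Therefore
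$$
\P[|\cA_t(0)|\geq2]\geq\sigma_\e\int_0^t\P[|\cA_{t'}(0)|=1]\,k(t-t')\,dt'\geq\frac{\sigma_\e}2\int_{t/2}^tk(t')\,dt'\geq c\,\sigma_\e t^{1-\beta}.
$$
\hfill$\Box$

\medskip
For Proposition~\ref{prop:dual} we need two facts about the neutral system, whose proofs we postpone.

\begin{lemma}\label{lem:TV}
For $t>0$ and $A\in\cS$, $P_t(A)$ is absolutely continuous and $\|P^\e_t(A)-P_t(A)\|\to0$.
\end{lemma}

\begin{lemma}\label{lem:deriv}
Fix $t>0$, $A\in\cS$ and $a\in A$, and let $A'=A\setminus\{a\}$. As $(\e,x,y)\to(0,a,a)$ with $x\neq y$, the signed measure
\begin{equation}\label{ratio}
\frac{P^\e_t(A'\cup\{x,y\})-P^\e_t(A'\cup\{x\})}{h_\e(x-y)}
\end{equation}
converges in total variation. Its limit is $\lim_{y\to a}|y-a|^{-\theta}\big(P_t(A\cup\{y\})-P_t(A)\big)$.
\end{lemma}

\noindent{\bf Proof of Proposition \ref{prop:dual}.}
In the integral defining $\cB P^\e_t(A)$, substitute $r=\e r'$. For fixed $r'$ and small $\e$, the ball contains at most one point $a$ of $A$, and the parents $z,z'$ tend to $a$. By Lemma~\ref{lem:deriv} and dominated convergence, which is justified by (\ref{coupling}) and (\ref{cstar}),
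\begin{equation}\label{Kconv}
\|\cB P^\e_t(A)-\cK_t(A)\|\to0\qquad\text{for all }t>0,\ A\in\cS .
\end{equation}

Let $Q^{\e,N}_t$ be the semigroup obtained by treating selective events as neutral whenever $|A|\geq N$. Put $\cK^{\e,N}_t(A)=\ind_{\{|A|<N\}}\cB P^\e_t(A)$. Iterating Duhamel's formula gives
$$
Q^{\e,N}_t=\sum_{j\geq0}\sigma_\e^j\int_{t_1+\cdots+t_j<t}dt_1\ldots dt_j\ P^\e_{t-t_1-\cdots-t_j}\,\cK^{\e,N}_{t_1}\cdots\cK^{\e,N}_{t_j}.
$$
Since $\|\cK^{\e,N}_t(A)\|\leq CNt^{-\beta}$, the series converges uniformly in $\e$, by (\ref{conv}). Pointwise convergence in total variation of uniformly bounded kernels is preserved under composition. So by Lemma~\ref{lem:TV} and (\ref{Kconv}), each term, and hence $Q^{\e,N}_t(A)$, converges in total variation. The limit is absolutely continuous, and is expressed in terms of $\sigma$, $P$ and $\cK$ alone.

To remove the truncation, write
$$
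Q^\e_t-Q^{\e,N}_t=\sigma_\e\int_0^tQ^{\e,N}_{t'}\,\ind_{\{|\cdot|\geq N\}}\,\cB Q^\e_{t-t'}\,dt' .
$$
Additivity, Lemma~\ref{lem:apriori}$(ii)$ and (\ref{cstar}) give $\|\cB Q^\e_t(A)\|\leq C|A|t^{-\beta}$. The second moment bound of Lemma~\ref{lem:apriori}$(i)$ holds for $Q^{\e,N}$, with the same proof. Hence
$$
\|Q^\e_t(A)-Q^{\e,N}_t(A)\|\leq C|A|^2/N,
$$
uniformly in $\e$, and $Q^\e_t(A)$ converges as claimed. The semigroup property passes to the limit. So does the first formula in (\ref{duhamel}), by (\ref{Kconv}) and the second moment bound. This gives (\ref{limiteq}). \hfill$\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{lem:TV}.}
Let $p^\e_t$ be the law of the displacement of a lineage. The stable law $p_t$ is the convolution of $p^\e_t$ with the law of the displacement due to events of radius less than $\e$, and the latter tends weakly to $\delta_0$. By (\ref{coupling}) for single points, $\|p^\e_t-p_t\|\to0$.

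Let $\hat P^\e_t$ and $\hat P_t$ be the kernels that move the points of a set independently, according to $p^\e_t$ and $p_t$. Fix $0<t_0<t$. The map $A\mapsto\hat P_{t_0}(A)$ is continuous in total variation. So by Proposition~\ref{prop:BEV}, $P^\e_{t-t_0}\hat P^\e_{t_0}(A)$ converges in total variation to the absolutely continuous measure $P_{t-t_0}\hat P_{t_0}(A)$. On the other hand, repeated use of Lemma~\ref{lem:one}$(ii)$ gives
$$
\limsup_{\e\to0}\big\|P^\e_t(A)-P^\e_{t-t_0}\hat P^\e_{t_0}(A)\big\|\leq\E\big[2\wedge C|A|^2t_0\,\delta_*^{-\alpha}\big],
$$
where $\delta_*>0$ is the infimum in Proposition~\ref{prop:BEV}. The right-hand side tends to $0$ with $t_0$. Thus $P^\e_t(A)$ converges in total variation to an absolutely continuous measure, which must be its weak limit. \hfill$\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{lem:deriv}.}
The idea is that the pair started from $x,y$ forgets its initial separation before it has had time to move, or to interact with $A'$. Fix a measurable $f$ with $|f|\leq1$. Constants may depend on $t$ and $A$, but not on $f$. For a finite set $\tilde A$ and $0\leq t'\leq t/2$, define
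\begin{align*}
\Phi_{t'}(\tilde A,x,y)&:=P^\e_{t-t'}f(\tilde A\cup\{x,y\})-P^\e_{t-t'}f(\tilde A\cup\{x\}),\\
\bar\Phi_{t'}(x,y)&:=\E\big[\Phi_{t'}(\cA^0_{t'}(A'),x,y)\big].
\end{align*}
Both are bounded by $2$ and vanish when $x=y$. We have to study $\Phi_0(A',x,y)/h_\e(x-y)$.

Let $0\leq t_0\leq t'\leq t/2$. By the Markov property, $\bar\Phi_{t_0}(x,y)$ is obtained from the expression for $\bar\Phi_{t'}(x,y)$ by replacing $x,y$ with the positions of their lineages after time $t'-t_0$. So (\ref{coupling}) and Lemma~\ref{lem:one}$(i)$ give, for all $b\in\R^d$,
\begin{equation}\label{reg}
|\bar\Phi_{t'}(x+b,y+b)-\bar\Phi_{t_0}(x,y)|\leq C\big((t'-t_0)^\beta+|b|^\theta+\e^\theta\big).
\end{equation}

Take $0<\delta\leq t_0\leq1\wedge(t/4)$ and $R\geq\e$. Suppose that $x,y\in B(a,\delta/2)$, with $\delta$ less than the distance from $a$ to $A'$. Let $X,Y$ be the lineages from $x,y$, and put
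$$
T=T_R,\qquad S=(T\wedge\delta)+t_0,\qquad\bar h=h_\e(x-y).
$$
The strong Markov property gives $\Phi_0(A',x,y)=\E[\Phi_S(\cA^0_S(A'),X_S,Y_S)]$. Replace $\cA^0(A')$ by the copy from Lemma~\ref{lem:one}$(ii)$ that is independent of $(X,Y)$. The integrand vanishes when $\tau\leq S$, so it changes only if the copy differs from the original by time $\tau\wedge2t_0$. By Lemma~\ref{lem:pair}$(iii)$, $\E[\tau\wedge2t_0]\leq C\bar h\,t_0^{1-\beta}$. Since $S$ is determined by $(X,Y)$, we obtain
$$
\Phi_0(A',x,y)=\E[\bar\Phi_S(X_S,Y_S)]+O(\bar h\,t_0^{1-\beta}).
$$

Next let $G=\{T\leq\delta,\ |X_T-a|\leq\delta\}$. By Markov's inequality, Lemma~\ref{lem:one}$(i)$ and Lemma~\ref{lem:pair}$(ii)$,
$$
\P[G^c]\leq C\delta^{-\alpha}\E[T]\leq C\bar h\,\delta^{-\alpha}R^{\alpha-\theta}.
$$
On $G$ we have $S=T+t_0$, and we replace $\bar\Phi_S(X_S,Y_S)$ by
$$
\bar\Phi_{t_0}(X_S-X_T+a,\ Y_S-X_T+a).
$$
Both vanish unless $\tau>t_0$. By (\ref{reg}), the error in expectation is therefore at most $C(\delta^\beta+\e^\theta)\bar h\,t_0^{-\beta}$. By the strong Markov property and translation invariance, the conditional expectation of the new expression given the past at time $T$ is $U(D_T)$, where
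$$
U(z):=\E\big[\bar\Phi_{t_0}(X_{t_0},Y_{t_0})\,\big|\,X_0=a,\ Y_0=a-z\big],\qquad|U|\leq2\wedge Ct_0^{-\beta}h_\e .
$$
Collecting the errors, we arrive at
$$
\bigg|\frac{\Phi_0(A',x,y)}{h_\e(x-y)}-\frac{\E_{x-y}[U(D_{T_R})]}{h_\e(x-y)}\bigg|\leq C\Big(t_0^{1-\beta}+t_0^{-\beta}(\delta^\beta+\e^\theta)+\delta^{-\alpha}R^{\alpha-\theta}\Big).
$$

Let $\eta>0$. Choose $t_0$, then $\delta$, then $R$, so that the right-hand side is at most $\eta$ for all small $\e$. Lemma~\ref{lem:pair}$(iv)$ now provides $\rho>0$ such that, for each $\e\leq\rho$, the measures (\ref{ratio}) for any two pairs of points of $B(a,\rho/2)$ are within $3\eta$ of each other in total variation. Take one of the pairs to be $(a,y')$, with $y'$ fixed. By Lemma~\ref{lem:TV}, its measure converges to
$$
|y'-a|^{-\theta}\big(P_t(A\cup\{y'\})-P_t(A)\big)
$$
as $\e\to0$. For small $\e$, all the measures (\ref{ratio}) with $x,y\in B(a,\rho/2)$ are therefore within $4\eta$ of this one. As $\eta$ is arbitrary, both assertions follow from the Cauchy criterion. \hfill$\Box$

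\section{Proof of Theorem \ref{th:fix}}\label{s:fix}

By Lemma~\ref{lem:apriori}$(iii)$, we can fix $\sigma_0\in(0,1]$ such that, when $\sigma_\e=\sigma_0$ and $\e\leq1/8$,
\begin{equation}\label{sigma0}
\chi(1)\leq3/2,\qquad\P[|\cA_1(0)|\geq2]\geq c .
\end{equation}
In this section and the next, given $s$, we choose the scale $\e$ by
$$
s=\sigma_0\,\e^{\alpha-\theta}.
$$
We assume that $\e\leq\e_0$ for a small constant $\e_0$, and this defines $s_0$. The first ingredient is that a large mass is very likely to succeed, however it is spread out.

\begin{lemma}\label{lem:large}
There exist $v_0>0$ and a continuous nondecreasing function $\pi_*$, with $\pi_*(M)\geq c(M\wedge1)$ and $\pi_*(M)\to1$ as $M\to\infty$, such that for all $\e\leq\e_0$, $t\geq1$ and all initial conditions,
$$
\E[w(t,x)]\geq\pi_*\bigg(\int_{B(x,v_0(t-1))}w(0,y)\,dy\bigg).
$$
\end{lemma}

We prove this at the end of the section.

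\medskip
\noindent{\bf Proof of part 2 of Theorem \ref{th:limit}.}
By monotonicity in $s$ we may assume that $s_n\to0$. Let $\e_n$ be the scale associated with $s_n$. Then $L_n:=\e_nn^{1/\alpha}\to\infty$, and $w^n(t,x)=w(L_n^\alpha t,L_nx)$. Since $w_0\neq0$, there is a $\rho$ such that $w(0,\cdot)$ has mass at least $cL_n^d$ in $B(0,\rho L_n)$ for large $n$. As $\alpha>1$, this ball is eventually contained in $B(L_nx,v_0(L_n^\alpha t-1))$. Lemma~\ref{lem:large} gives $\E[w^n(t,x)]\to1$ for each $x$. \hfill$\Box$

\medskip
We turn to Theorem~\ref{th:fix}. Let $M_t=\int w(t,x)dx$, with $M_0<\infty$. By duality,
\begin{equation}\label{firstmoment}
\E[w(t,x)]\leq\E\sum_{\xi\in\cA_t(0)}w(0,x+\xi),\qquad\text{so that}\qquad\E[M_t]\leq\chi(t)M_0 .
\end{equation}
For $R\geq\e$, let $S_R$ be the time of the first event of radius at least $R$ whose first parent has type $1$. Such events occur at rate $\mu_RM_t$, where $\mu_R=R^{-\alpha-d}/(\alpha+d)$. Hence
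\begin{equation}\label{SR}
\P[S_R\leq t]=\mu_R\int_0^t\E[M_{t'};S_R>t']\,dt',\qquad M_{S_R}\geq uV_R\ \text{ on }\{S_R<\infty\}.
\end{equation}

\medskip
\noindent\emph{Step 1: a supermartingale.} We claim that there is a constant $C_1$ such that
\begin{equation}\label{super}
\E[1\wedge C_1M_1]\leq1\wedge C_1M_0 .
\end{equation}
Consider first the neutral process, for which $M$ is a martingale. By optional stopping, $\P[S_R\leq1]\leq M_0/(uV_R)$, and $\E[M_t;S_R>t]$ is nonincreasing in $t$. Then (\ref{SR}) gives $\E[M_1;S_R>1]\leq M_0/(uV_R\mu_R)$. Fix $R$ so small that $uV_R\mu_R\geq4$, take $\e_0\leq R$, and put $C_1=4/(uV_R)$. In the neutral case we obtain
$$
\E[1\wedge C_1M_1]\leq\P[S_R\leq1]+C_1\E[M_1;S_R>1]\leq C_1M_0/2 .
$$
In the monotone coupling, selection increases $M_1$ by a nonnegative amount. By (\ref{sigma0}) and (\ref{firstmoment}), the mean of this amount is at most $M_0/2$. This proves (\ref{super}).

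\medskip
\noindent\emph{Step 2: fixation or loss.} Let $F$ be the event that $S_R<\infty$ for every $R$. By (\ref{SR}), $\int_0^{S_R}M_t\,dt$ has finite mean, so $\int_0^\infty M_t\,dt<\infty$ on $F^c$. An event whose ball has mean frequency $\bar w$ changes $M$ by at most $3uV_r\bar w$ in expected absolute value. The compensator of the total variation of $M$ is therefore at most
$$
3u\int V_r\,\mu_\e(dr)\int_0^\infty M_t\,dt .
$$
On $F^c$ it follows that $M$ has finite variation, and so $M_t\to0$.

Let $\bar w_t$ be the average of $w(t,\cdot)$ over a fixed ball. It tends to $0$ on $F^c$. The strong Markov property at $S_R$, Lemma~\ref{lem:large} and Fatou's lemma give
\begin{equation}\label{sandwich}
\pi_*(uV_R)\,\P[S_R<\infty]\leq\liminf_{t\to\infty}\E[\bar w_t]\leq\limsup_{t\to\infty}\E[\bar w_t]\leq\P[F].
\end{equation}
Letting $R\to\infty$, we find that $\E[\bar w_t]\to\P[F]$, and hence $\bar w_t\to\ind_F$ in $L^1$. This proves part 1.

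Write $\pi(w(0,\cdot))$ for $\P[F]$. The Markov property gives $\pi(w(0,\cdot))=\E[\pi(w(t,\cdot))]$. If the ball has volume $1/C_1$, then $\bar w_t\leq1\wedge C_1M_t$. So (\ref{super}) and Lemma~\ref{lem:large} yield
\begin{equation}\label{pibounds}
c(M_0\wedge1)\leq\pi(w(0,\cdot))\leq1\wedge C_1M_0 .
\end{equation}

\medskip
\noindent\emph{Step 3: reduction to a finite time.} For $\lambda>0$ let $G(t)=\E[1-e^{-\lambda M_t}]$. By concavity,
$$
1-e^{-\lambda M}\geq(1-e^{-\lambda/C_1})(1\wedge C_1M).
$$
With (\ref{pibounds}) at time $t$, this gives $G(t)\geq(1-e^{-\lambda/C_1})\P[F]$. In the other direction,
$$
G(t)\leq\P[S_R<\infty]+\lambda\,\E[M_t;S_R>t].
$$
Average over $t\in[0,T]$, and use (\ref{SR}) and (\ref{sandwich}). We obtain
\begin{equation}\label{finite}
(1-e^{-\lambda/C_1})\,\P[F]\leq\frac1T\int_0^TG(t)\,dt\leq\frac{1+\lambda/(T\mu_R)}{\pi_*(uV_R)}\,\P[F].
\end{equation}
By choosing $\lambda$ and $R$ large, and then $T$ large, we can make both prefactors as close to $1$ as we wish, uniformly in $\e$ and in the initial condition.

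\medskip
\noindent\emph{Step 4: passage to the limit.} In the setting of part 2, the rescaled initial condition is $w_0^\e=w_0(\cdot/\e)$, with mass $m=\e^d\int w_0$. We claim that, for each $t>0$, $G(t)/m$ converges as $\e\to0$ to a limit that does not depend on $w_0$.

The quantity $G(t)$ is unchanged if we start from $w^\e_0(\cdot-y)$, with $y$ in the unit cube $J=[0,1]^d$. Let $G_\rho(t,y)$ be defined like $G(t)$ for this initial condition, but counting only the mass in $B(0,\rho)$. By (\ref{firstmoment}), for small $\e$,
\begin{equation}\label{cut}
0\leq G(t)-G_\rho(t,y)\leq\lambda m\,\E\big|\cA_t(0)\setminus B(0,\rho-\sqrt d-1)\big| .
\end{equation}
By Proposition~\ref{prop:dual} and Lemma~\ref{lem:apriori}$(i)$, the last expectation tends to $0$ when $\e\to0$ and then $\rho\to\infty$.

Let $\cP_\rho$ be an independent Poisson process of intensity $\lambda$ on $B(0,\rho)$. The Laplace functional of $\cP_\rho$ and (\ref{duality}) give
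$$
\frac1m\int_JG_\rho(t,y)\,dy=\E\big[\varphi_\e(\cA_t(\cP_\rho))\big],\qquad\varphi_\e(A):=\frac1m\int_J\Big(1-\prod_{a\in A}\big(1-w_0^\e(a-y)\big)\Big)dy .
$$
We have $0\leq\varphi_\e(A)\leq|A|$. If $A$ avoids the boundary of $J$, then $\varphi_\e(A)=|A\cap J|$ for small $\e$, because $w_0$ has bounded support. By convergence in total variation and the second moment bound, the expectation above tends to the mean number of points in $J$ at time $t$ for the limiting dual started from $\cP_\rho$. Together with (\ref{cut}), this proves the claim.

Since $G(t)/m\leq\lambda\chi(t)$, the time average in (\ref{finite}), divided by $m$, also converges. Hence $\P[F]/m$ converges to a limit $\kappa_0$ that does not depend on $w_0$, and $0<\kappa_0<\infty$ by (\ref{pibounds}). As $m=(s/\sigma_0)^{d/(\alpha-\theta)}\int w_0$, part 2 holds with $\kappa=\kappa_0\,\sigma_0^{-d/(\alpha-\theta)}$. This completes the proof of Theorem~\ref{th:fix}. \hfill$\Box$

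\medskip
\noindent{\bf Proof of Lemma \ref{lem:large}.}
We first show that there exist $v_0>0$ and a function $\delta(K)\to0$ as $K\to\infty$, such that
\begin{equation}\label{steer}
\P[\cA_t(x)\cap B(z,K)=\emptyset]\leq\delta(K)\qquad\text{whenever }|x-z|\leq v_0t .
\end{equation}
By (\ref{sigma0}) and Proposition~\ref{prop:dual}, there is a $K_0$ such that, for all $\e\leq\e_0$, the diameter of $\cA_1(0)$ lies in $[1/K_0,K_0]$ with probability at least $c$. Let $\xi$ be the lineage from $0$. For a unit vector $e$, let $\zeta$ be the point of $\cA_1(0)\cap B(\xi_1,K_0)$ that maximises $\la\zeta,e\ra$. By rotational invariance, the law of $(\la\zeta,e\ra,|\zeta|)$ does not depend on $e$. Now $\E[\xi_1]=0$ and $\la\zeta-\xi_1,e\ra\geq0$. With probability at least $c$, some admissible point is at distance at least $1/(2K_0)$ from $\xi_1$. Averaging over $e$, we obtain
\begin{equation}\label{drift}
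\E\la\zeta,e\ra\geq c,\qquad\E|\zeta|^p\leq C,
\end{equation}
where $p\in(1,\alpha)$ is fixed.

Let $n=\lfloor t\rfloor$, and let $Y_0$ be the position of the lineage from $x$ at time $t-n$. Given $Y_k$, let $e_k$ be the direction from $Y_k$ to $z$. Choose $Y_{k+1}=Y_k+\zeta_k$ by the rule above, with $e=e_k$, among the potential ancestors of $Y_k$ one unit of time later. Then $Y_n\in\cA_t(x)$. Put $R_k=|Y_k-z|$ and
$$
\eta_k=-\la\zeta_k,e_k\ra+\min\big(2|\zeta_k|,\,|\zeta_k|^2/K_1\big).
$$
The pairs $(\eta_k,|\zeta_k|)$ are i.i.d., with $p$-th moments bounded uniformly in $\e$. By (\ref{drift}), we can fix $K_1$ large and $v_0>0$ so that $\E[\eta_k]\leq-3v_0$. Distinguishing the cases $R_k\geq K_1$ and $R_k<K_1$, we have
$$
R_{k+1}\leq\max\big(R_k+\eta_k,\ K_1+|\zeta_k|\big).
$$
Iterating, and using $|x-z|\leq v_0(n+1)$, we get $R_n\leq|Y_0-x|+v_0+K_1+W+W'$, where
$$
W=\max_{0\leq j\leq n}\sum_{i=1}^j(\eta_{n-i}+2v_0),\qquad W'=\max_{0\leq j<n}\big(|\zeta_{n-1-j}|-2v_0j\big)
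$$
(with $W'=0$ if $n=0$). A union bound gives $\P[W'>K]\leq CK^{1-p}$. The $p$-th moment of a sum of $j$ centred copies of $\eta_0$ is at most $Cj$ \cite{vBE}. Doob's inequality on dyadic blocks therefore gives
$$
\P[W>K]\leq\sum_{i\geq0}\frac{C\,2^i}{(K+v_02^{i-1})^p}\leq CK^{1-p}.
$$
This proves (\ref{steer}).

Now let $M$ be the initial mass in $B(x,v_0(t-1))$, and let $K$ be large. Cut this ball into pieces using a grid of cubes of diameter $K$. We can select pieces $J_i$, at mutual distances at least $100K$, whose masses $m_i$ add up to at least $cM$, where $c$ depends only on $d$. Pick $z_i\in J_i$. Call $i$ \emph{good} if $\cA_{t-1}(x)$ contains a point $a_i\in B(z_i,K)$, and no event of radius greater than $5K$ meets $B(z_i,20K)$ during $[t-1,t]$. By (\ref{steer}), each index fails to be good with probability at most $\delta(K)+CK^{-\alpha}$. By Markov's inequality, the good indices carry at least half of $\sum m_i$ with probability at least $1-\delta'(K)$, where $\delta'(K)\to0$.

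Condition on $\cA_{t-1}(x)$ and on the events of radius greater than $5K$. Give the points of $\cA_t(x)$ independent types, sampled from $w(0,\cdot)$. For good $i$, let $H_i$ be the event that the lineage from $a_i$ stays in $B(z_i,20K)$ during $[t-1,t]$, and ends at a point of type $1$. These events depend on disjoint regions of space, so they are conditionally independent.

To bound the probability of $H_i$, separate the jumps due to radii in $[4K,5K]$ from those due to smaller radii. With probability at least $1/2$, the latter displace the lineage by at most $K$ throughout $[t-1,t]$. Independently, with a probability depending only on $K$, there is exactly one jump of the former kind. It has size at most $10K$, and its density is bounded below on $B(0,3K)$. Hence $H_i$ has conditional probability at least $c_Km_i$, where $c_K\in(0,1]$. By duality, after decreasing $c_K$,
$$
\E[w(t,x)]\geq(1-\delta'(K))\,(1-e^{-c_KM}).
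$$
We take $\pi_*(M)$ to be the supremum of the right-hand side over large $K$. \hfill$\Box$

\section{Proof of Theorem \ref{th:speed}}\label{s:speed}

We keep the scale $\e$ chosen in \S\ref{s:fix}. The main work is the following upper bound.

\begin{lemma}\label{lem:linear}
There is a constant $V$, independent of $\e\leq\e_0$, such that $\P[\cA_t(0)\subset B(0,Vt)]\to1$ as $t\to\infty$.
\end{lemma}

Let us first deduce the theorem. Put $Z_t=\max\{\xi_{(1)}:\xi\in\cA_t(0)\}$. By duality and reflection, $\E[w(t,x)]=\P[Z_t\geq x_{(1)}]$. Define
$$
v:=\sup_{t>0}\E[Z_t]/t .
$$
By (\ref{drift}), $v\geq c$. Suppose that at each multiple of a time $t_0$ we keep only the rightmost potential ancestor. This bounds $Z_t$ from below by a sum of $\lfloor t/t_0\rfloor$ independent copies of $Z_{t_0}$, plus the displacement of a lineage over a time less than $t_0$. The negative part of $Z_{t_0}$ is integrable. So the law of large numbers shows that $\E[(v'-Z_t/t)^+]\to0$ for every $v'<v$. Lemma~\ref{lem:linear} then forces $v\leq V$. Since also $\E[Z_t/t]\leq v$, it follows that $Z_t/t\to v$ in $L^1$.

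In the original units the speed is
$$
v(s)=\e^{\alpha-1}v=v\,(s/\sigma_0)^{(\alpha-1)/(\alpha-\theta)},\qquad c\leq v\leq V .
$$
This proves Theorem~\ref{th:speed}. \hfill$\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{lem:linear}.}
Call an event \emph{large} if its radius exceeds $1$, and \emph{small} otherwise. A given point is covered by large events at rate $\lambda_*=\int_1^\infty V_r\,\mu(dr)<\infty$.

\medskip
\noindent\emph{Step 1: small events.} Let $\cC_t$ be the dual started from $0$ and driven by the small events only. We claim that
\begin{equation}\label{expmoment}
\phi(t):=\E\sum_{y\in\cC_t}e^{|y|}\leq e^{C(1+t)}.
\end{equation}
By additivity $\phi$ is submultiplicative, so it is enough to consider $t\leq1$. We use a tilde for the system driven by small events. Given the small events, the probability that no large event covers either of two lineages before time $t$ is at least $e^{-2\lambda_*t}$. Hence
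$$
\tilde\P_x[\tau>t]\leq e^{2\lambda_*}\,\P_x[\tau>t]\leq Ch_\e(x)t^{-\beta}.
$$
A lineage $Y$ now has jumps of size at most $2$ and bounded variance, so $\tilde\E[e^{|Y_t-Y_0|}]\leq C$. Distinguish whether or not $Y$ leaves $B(Y_0,1)$ by time $t$, and use the strong Markov property and Lemma~\ref{lem:one}$(i)$. We find that
$$
\tilde\E_x\big[e^{|Y_t-Y_0|};\tau>t\big]\leq e\,\tilde\P_x[\tau>t]+C\,\tilde\E_x[\tau\wedge t]\leq Ch_\e(x)t^{-\beta}.
$$
For $f(A)=\sum_{a\in A}e^{|a|}$, this and (\ref{cstar}) give $\tilde P^\e_tf\leq Cf$ and $\tilde\cB\tilde P^\e_tf\leq Ct^{-\beta}f$. Duhamel's formula and Gronwall's lemma prove (\ref{expmoment}).

\medskip
\noindent\emph{Step 2: chains.} Let $t\geq1$. Every point of $\cA_t(0)$ is the endpoint of a \emph{chain}, by which we mean the following data.
\begin{enumerate}
\item Large events $(t_i,x_i,r_i)$, $1\leq i\leq n$, with $0=t_0<t_1<\cdots<t_n<t_{n+1}=t$.
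\item A parent $z_i$ of each of these events, together with $z_0=0$.
\item For $0\leq i\leq n$, a point $y_{i+1}$ of the small-event dual started from $z_i$ at time $t_i$ and run until time $t_{i+1}$. For $i<n$ we require that $y_{i+1}\in B(x_{i+1},r_{i+1})$.
\end{enumerate}
The endpoint is $y_{n+1}$. Put $\Sigma=\sum_{i=0}^n|y_{i+1}-z_i|$. By Mecke's formula, and the independence of the events in disjoint time intervals,
$$
\E\sum_{\text{chains}}e^{n+\Sigma}\leq\sum_{n\geq0}(2e\lambda_*)^n\int_{0<t_1<\cdots<t_n<t}dt_1\ldots dt_n\prod_{i=0}^n\phi(t_{i+1}-t_i)\leq e^{C_2t}
$$
for some constant $C_2$. With probability at least $1-e^{-t}$, every chain therefore satisfies
\begin{equation}\label{chain}
n+\Sigma\leq(C_2+1)t .
\end{equation}

\medskip
\noindent\emph{Step 3: large radii along a path.} Regard the events as points $(t_i,x_i)$ of $\R^{1+d}$. Those with radii in $(2^j,2^{j+1}]$ form a Poisson process of intensity at most $C2^{-j(\alpha+d)}$. Let $b=(\alpha-1)/(2d+2)$ and $\ell\geq1$, and let $k$ be the least integer greater than $\ell\,2^{-j(1+b)}$. The expected number of polygonal paths from the origin, of length at most $\ell$, whose successive vertices are $k$ distinct such events, is at most
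$$
\frac{\big(C2^{-j(\alpha+d)}\ell^{d+1}\big)^k}{((d+1)k)!}\leq\big(C_3\,2^{-j(\alpha-1)/2}\big)^k .
$$
Fix $j_0\geq0$ so large that $C_32^{-j_0(\alpha-1)/2}\leq1/2$ and $\sum_{j\geq j_0}2^{1-jb}\leq1/8$. The sum of the bounds above over $j\geq j_0$ is at most $C\ell^{-c}$. Indeed, $k\geq\sqrt\ell$ when $2^{j(1+b)}\leq\sqrt\ell$, and the remaining terms are dominated by a geometric series. Now sum over $\ell=t,2t,4t,\ldots$. With probability at least $1-Ct^{-c}$, the following holds for every $\ell\geq t$: along any polygonal path from the origin of length at most $\ell$, the radii exceeding $2^{j_0}$ of the events visited add up to at most $\ell/4$.

\medskip
Finally, suppose that this property and (\ref{chain}) both hold. For a given chain, set
$$
\ell=t+\Sigma+2\sum_{i=1}^nr_i .
$$
The polygonal path from the origin through $(t_1,x_1),\ldots,(t_n,x_n)$ has length at most $\ell$, and $|y_{n+1}|\leq\ell$. Splitting the radii at $2^{j_0}$ gives
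$$
\ell\leq t+\Sigma+2^{j_0+1}n+\ell/2 .
$$
By (\ref{chain}), $\ell\leq Vt$ for a constant $V$ that does not depend on $\e$. \hfill$\Box$

\end{document}
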